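\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
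\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tor}{\mathrm{tors}}
\newcommand{\tg}[2]{\Z/#1\Z\times\Z/#2\Z}
\newcommand{\ang}[1]{\langle #1\rangle}

\title[Torsion over number fields of arbitrary degree]
{The shape of torsion groups of elliptic curves over number fields of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$, with torsion group $\tg{m}{n}$, where $m\mid n$. We prove that $d\gg_\eps (m^3n)^{1/2-\eps}$. In other words, a non-cuspidal point of $X_1(m,n)$ has degree $\gg_\eps (mn)^{1/2-\eps}$ over the field of definition $\Q(\zeta_m)$, uniformly in $m$ and $n$. The exponent is optimal when $m=n$.

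The proof compares two estimates for the N\'eron--Tate height of the sum of the conjugates of a point of low degree. The upper bound comes from Kato's theorem and a family of Hecke relations with controlled signs. The lower bound comes from a determinant of theta functions. No computer calculations are used.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$ and $E$ an elliptic curve over $K$. The finite group $E(K)_\tor$ has the form $\tg{m}{n}$ with $m\mid n$, and one would like to know which pairs $(m,n)$ occur for a given $d$. The answer is due to Mazur \cite{Mazur} for $d=1$, to Kenku, Momose and Kamienny \cite{KM,Kamienny} for $d=2$, and to Derickx, Etropolski, van Hoeij, Morrow and Zureick-Brown \cite{DEHMZ} for $d=3$. Derickx and Najman \cite{DN} settled $d=4$, and Najman \cite{N5,N6} has since settled $d=5$ and $d=6$.

For general $d$ the list is finite by Merel's theorem \cite{Merel}; see \cite{Yap} for a new proof. The bounds of Oesterl\'e (see \cite{DKSS}) and Parent \cite{Parent99} are exponential in $d$. Hindry and Silverman \cite{HS} proved that $mn\ll d\log(2d)$ for curves with good reduction everywhere, and asked whether $mn\ll d\log\log d$ always holds. Derickx and Stoll \cite{DS} obtain a linear bound for torsion primes from conjectures on analytic ranks. In the classifications above, $m$ is restricted by the condition $\varphi(m)\mid d$ coming from the Weil pairing.

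In this paper we restrict the pair $(m,n)$ in all degrees at once, with no hypothesis on $E$ or $K$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a $c_\eps>0$ with the following property. If $E$ is an elliptic curve over a number field $K$ of degree $d$ and $\tg{m}{n}\subseteq E(K)$, where $m\mid n$, then
\[ d\geq c_\eps\,(m^3n)^{1/2-\eps}. \]
\end{theorem}

\begin{corollary}\label{cor:main}
If $E(K)_\tor\simeq\tg{m}{n}$, then $\#E(K)_\tor\ll_\eps [K:\Q(\zeta_m)]^{2+\eps}$. In particular, for each $e$ only finitely many of the curves $X_1(m,n)$ have a non-cuspidal point of degree $e$ over $\Q(\zeta_m)$.
\end{corollary}

The corollary follows from $d\leq m[K:\Q(\zeta_m)]$. Merel's theorem does not give its last assertion, as $\varphi(m)$ is unbounded. The $m$-division field of $y^2=x^3+x$ has degree at most $2m^2$, so the exponent $2$ in the corollary cannot be lowered. We do not answer the question of Hindry and Silverman. Our lower bound for $d$ falls short of the expected $(mn)^{1-\eps}$ by a factor $\sqrt{n/m}$; see Remark \ref{rem:end}.

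The use of the rank $0$ part of a modular Jacobian goes back to Mazur, Kamienny and Merel. The closest precedent for our approach is the work of Parent \cite{Parent18}, who combined it with Arakelov theory and Mumford's gap principle \cite{Mumford} to bound the heights of quadratic points on $X_0(p)$. We also use the averaging argument of \cite{HS}, an interpolation determinant in the sense of Laurent \cite{Laurent}, and an elementary case of the zero estimates on algebraic groups \cite{Philippon}. The operator \eqref{eq:fq} is modelled on the Eisenstein operator $T_q-q\ang q-1$, which also drives the arguments of \cite{DN}.

\subsection{Overview}
Let $D$ be the sum of the $d$ conjugates of a point violating Theorem \ref{thm:main}, and let $h$ be the height of its $j$-invariant.
\begin{itemize}
\item In Section \ref{sec:aux} we show that $h$ is large, and we estimate Green functions on $X(n)$.
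\item In Section \ref{sec:pairing} we bound the height pairing of two points from both sides. This gives $\ang{D,D}\gg dh$. It also shows that $\ang{D,D'}$ is negative, up to a small error, if $D'$ is effective and disjoint from $D$.
\item In Section \ref{sec:relations} we construct combinations of Hecke operators that kill the class of $D$.
\item In Section \ref{sec:proof} we combine these with the sign condition to get $\ang{D,D}=o(dh)$.
\end{itemize}

\section{Conventions and notation}

As in \cite{DN}, $X_1(m,n)$ is the geometrically irreducible modular curve over $\Q(\zeta_m)$ attached to $\tg{m}{n}$, and $X(n):=X_1(n,n)$. We put $N:=mn$. The number of divisors of $k$ is $\sigma_0(k)$ and their sum is $\sigma_1(k)$. In Sections \ref{sec:prev}--\ref{sec:relations}, the letter $C$ and all implied constants are absolute.

For a place $v$ of a number field $L$, the absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $n_v:=[L_v:\Q_v]/[L:\Q]$. We put $e_v:=1$ if $v$ is archimedean and $e_v:=0$ otherwise. The Weil height is $h(\alpha):=\sum_v n_v\log^+|\alpha|_v$, and $h(x):=h(j(x))$ for a non-cuspidal point $x$ of a modular curve. If $E$ and $E'$ are related by an isogeny of degree $k$, then (see \cite{Pazuki})
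\begin{equation}\label{eq:isog}
h(j(E'))\leq h(j(E))+C\log(2k).
\end{equation}

By the Manin--Drinfeld theorem, a divisor $A$ on a modular curve defines a class in $J(\Qbar)\otimes\R$, obtained by subtracting any cuspidal divisor of the same degree. We write $\ang{A,B}$ for the N\'eron--Tate pairing of these classes, and $|A|^2:=\ang{A,A}$. On a geometrically disconnected curve we sum over the components. For a finite map $\pi$ of modular curves, $\pi_*$ is adjoint to $\pi^*$, so $\ang{\pi^*A,\pi^*B}=\deg\pi\cdot\ang{A,B}$.

\section{Previous results}\label{sec:prev}

\begin{theorem}[Hindry--Silverman \cite{HS}]\label{thm:HS}
If $E$ has good reduction everywhere over a number field $K$ of degree $d$, then $\#E(K)_\tor\ll d\log(2d)$.
\end{theorem}

After adjoining $E[12]$, one sees that the same bound holds whenever $j(E)$ is integral.

\begin{theorem}[Kato {\cite[Corollary 14.3]{Kato}}, Shimura \cite{Shimura}]\label{thm:Kato}
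Let $F$ be a newform of weight $2$ and $A_F/\Q$ its abelian variety. If $L(F,1)\neq0$, then $A_F(\Q)$ is finite.
\end{theorem}

Let $\pi$ be the unitary representation of $\GL_2(\A_f)$ generated by $F$. The group $\Q^\times$ acts trivially on it. Put $\|g\|:=|\det g|_f^{-1}\in\Q_{>0}$. For a Schwartz function $\Phi$ on $M_2(\A_f)$, let $\hat\Phi$ and $\check\Phi$ be its Fourier transform and inverse Fourier transform for the trace pairing, and set
\[ Z^\pm(\Phi,s):=\int_{\GL_2(\A_f)}\Phi(g)\|g\|^{-s}\pi(g^{\pm1})\,dg. \]

\begin{theorem}[Godement--Jacquet \cite{GJ}]\label{thm:GJ}
The matrix coefficients of $Z^+(\Phi,s)$ are products of $L(F,s)$ with finite linear combinations of functions $a^s$, $a\in\Q_{>0}$. With a sign independent of $\Phi$, one has
\[ (2\pi)^{-s}\Gamma(s)Z^+(\Phi,s)=\pm(2\pi)^{s-2}\Gamma(2-s)Z^-(\hat\Phi,2-s). \]
\end{theorem}

We need two facts about the N\'eron functions $\lambda_v$ of $E$, normalized as in \cite[Chapter VI]{Silverman}, so that $\sum_v n_v\lambda_v(P)=0$ for a torsion point $P\neq0$. See \cite{HS,BP}; the archimedean case of the first fact is due to Elkies.
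\begin{itemize}
\item[(N1)] For any set of $M$ points, $\sum_{P\neq P'}\lambda_v(P-P')\geq-CM(\log^+|j|_v+e_v\log 2M)$.
\item[(N2)] If $e_v=1$ or $|j|_v>1$, the uniformization $\C_v^\times/q^\Z$ (with $|q|_v$ minimal) gives a homomorphism $\rho_v(u):=\log|u|_v/\log|q|_v$ to $\R/\Z$. If $\rho_v(P)$ is within $\frac1{10}$ of $0$, then $\lambda_v(P)\geq\frac1{30}\log^+|j|_v-Ce_v$.
\end{itemize}

Finally we recall the Siegel functions $s_a$, for $0\neq a\in(\Z/n\Z)^2$; see \cite[Chapter 2]{KL}. They are defined up to roots of unity, and $s_a^{12n}$ is a modular unit on $X(n)$. At every place,
\begin{equation}\label{eq:siegel}
\log|s_a|_v\leq\tfrac1{24}\log^+|j|_v+Ce_v.
\end{equation}
The cusps of $X(n)$ are indexed by the primitive vectors $c\in(\Z/n\Z)^2$ up to sign, and $t_c:=q^{1/n}$ is a parameter at $c$. The order of $s_a$ at $c$ is $\frac n2B_2(\{a\cdot c/n\})$. Up to a root of unity, its leading coefficient is $1$ if $a\cdot c\neq0$. For the other $a$ it is $1-\zeta$, where $\zeta$ runs once through the non-trivial $n$-th roots of unity.

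\section{Auxiliary results}\label{sec:aux}

\subsection{Points of low degree have large height}

\begin{lemma}\label{lem:height}
Let $\kappa>0$, and let $N$ be large in terms of $\kappa$. Suppose that $G\simeq\tg{m}{n}$ is a subgroup of $E(K)$, that $j=j(E)$ is not integral, and that $d=[K:\Q]\leq N^{1-\kappa}$. Then
\[ h(j)\gg\frac{Nn}{\sigma_0(n)d}. \]
\end{lemma}

\begin{proof}
Write $h=h(j)$. Take $M\geq2$ points of $G$, and a set $S$ of places at which (N2) applies to all their differences. Summing (N1) and (N2) over all places gives
\begin{equation}\label{eq:HS}
\sum_{v\in S}n_v(\log^+|j|_v-Ce_v)\leq C(h+\log N)/M.
\end{equation}
If $S$ is a single place, we can take $M\geq N/10$. A finite place with $|j|_v>1$ has $n_v\log|j|_v\geq(\log2)/d$. Hence $h\gg N^\kappa$, and we may drop $\log N$ from \eqref{eq:HS}. At each archimedean place we get $\log^+|j|_v\ll1+dh/N$. So the finite places contribute at least $h/2$ to $h$.

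Let $P\in G$ have order $n$. For some $t\mid n$, the finite places with $|j|_v>1$ at which $\rho_v(P)$ has order $t$ contribute at least $h/(2\sigma_0(n))$. Applying \eqref{eq:HS} to these places and the multiples of $tP$ gives $n/t\ll\sigma_0(n)$. At such a place the uniformization is defined over a quadratic extension of $K_v$, so $-\ord_v(j)\geq t/2$ and $n_v\log|j|_v\gg t/d$. Now \eqref{eq:HS} for this place alone gives $h\gg Nt/d$.
\end{proof}

\subsection{Green functions on $X(n)$}

Let $12\mid n$, and let $V\asymp n^3$ be the degree of $j$ on $X(n)$. There are $V/n$ cusps. We work over a sufficiently large number field, and at finite places we use potential theory on the Berkovich curve \cite{Thuillier}.

For finite $v$, the Tate curve shows that $\{|j|_v>1\}$ is the disjoint union of the discs $|t_c|_v<1$, on which $|j|_v=|t_c|_v^{-n}$. Their boundary points $\xi_c$ are the points above the Gauss point of the $j$-line. Let $\nu_c$ be the Dirac measure at $\xi_c$. For archimedean $v$, write $t_c=e^{2\pi i\tau/n}$ and let $\nu_c$ be the uniform probability measure on the circle $\im\tau=2$ around $c$.

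In both cases put $\mu_v:=\frac nV\sum_c\nu_c$. Let $g_v(x,y)$ be the symmetric Green function of $\mu_v$, with singularity $-\log|x-y|_v$ and with $\int g_v(x,y)\,d\mu_v(y)=0$. Thus $g_v(x,\cdot)$ is subharmonic away from $x$, and superharmonic away from the support of $\mu_v$. For $x\neq y$ put $(x,y):=\sum_vn_vg_v(x,y)$.

By the Faltings--Hriljac theorem \cite{Faltings,Hriljac}, $(A,B)=-\ang{A,B}$ for disjoint divisors of degree $0$. For $a\in\{1,2,3,4\}$ we have $g_v(x,j^*a)=-\log|j(x)-a|_v+\log^+|j(x)|_v+O(e_v)$, and the class of $j^*a$ is zero. Taking $A=x-j^*a/V$ and $B=y-j^*b/V$ for suitable $a$ and $b$, we get
\begin{equation}\label{eq:FH}
\ang{x,y}=-(x,y)+\frac{h(x)+h(y)+O(1)}{V}\qquad(x\neq y\text{ non-cuspidal}).
\end{equation}

We attach a cusp $c_v(x)$ to each non-cuspidal $x$. For finite $v$ it is the centre of the disc containing $x$, and is arbitrary if $|j(x)|_v\leq1$. For archimedean $v$ it is a cusp for which the coordinate $\im\tau$ of $x$ is maximal. In that case $\im\tau\geq\sqrt3/2$ and $2\pi\im\tau=\log^+|j(x)|_v+O(1)$.

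Put $\epsilon_v:=Cn^{-2}$ for archimedean $v$ and $\epsilon_v:=Cn^{-3}\log|n|_v^{-1}$ for finite $v$. Then $\sum_vn_v\epsilon_v\ll n^{-2}$.

\begin{lemma}\label{lem:lower}
Let $x$ be a non-cuspidal point of $X(n)$.
\begin{itemize}
\item[a)] We have $(x,c)\ll(h(x)+n)/n^3$ for every cusp $c$.
\item[b)] We have $g_v(x,y)\geq-\epsilon_v$ for every $y\neq x$.
\item[c)] Suppose $y=c_v(x)$, or $y=\gamma x\neq x$ with $\gamma\in\SL_2(\Z/n\Z)$ fixing $c_v(x)$. Then $g_v(x,y)\geq\frac1n\log^+|j(x)|_v-Ce_v-\epsilon_v$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $\bar k$ denote the inverse of $k$ modulo $n$, and put
\[ \beta_a:=\frac{4\pi^2}{n^3}\sum_{k\geq1,\ (k,n)=1}\frac{\mu(k)}{k^2}\cos\frac{2\pi\bar k\,(a\cdot c)}{n}=O(n^{-3}). \]
We have $B_2(\{z\})=\sum_{k\neq0}e^{2\pi ikz}/(2\pi^2k^2)$. By M\"obius inversion, $\sum_a\beta_a\frac n2B_2(\{a\cdot c'/n\})$ is therefore $1$ if $c'=\pm c$ and $0$ otherwise. The term $a=0$ equals $n/V$. So $\sum_{a\neq0}\beta_a\ddiv s_a=c-j^*\infty/V$, and
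\begin{equation}\label{eq:cusp}
g_v(x,c)=-\sum_{a\neq0}\beta_a\log|s_a(x)|_v+\ell_v(x)/V+\mathrm{const}_v,
\end{equation}
where $\ell_v=\log^+|j|_v$ for finite $v$ and $\ell_v=2\pi\max(\im\tau-2,0)$ for archimedean $v$.

The mean of $\log|s_a|_v$ over a circle $|t_{c'}|_v=r$ is $\ord_{c'}(s_a)\log r$ plus the logarithm of the absolute value of the leading coefficient. With $r=1$ this is also its value at $\xi_{c'}$. The sum $\sum_\zeta\bigl|\log|1-\zeta|_v\bigr|$ is $O(n)$ for archimedean $v$ and $\log|n|_v^{-1}$ for finite $v$. So the leading coefficients contribute $O(\epsilon_v)$ to every such mean of \eqref{eq:cusp}. Integrating against $\mu_v$ gives $\mathrm{const}_v=O(\epsilon_v)$, and a) follows from the product formula.

b) Let $v$ be finite. We have just seen that $g_v(\xi_{c'},\xi_c)=g_v(\xi_{c'},c)=O(\epsilon_v)$. Let $\mathcal G_v\geq0$ be the Green function of the complement of the points $\xi_c$, with boundary values $0$. After enlarging $C$, the maximum principle in each variable gives
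\begin{equation}\label{eq:finite}
|g_v(x,y)-\mathcal G_v(x,y)|\leq\epsilon_v.
\end{equation}

Let $v$ be archimedean. Let $\mathcal G_c$ be the Green function of the disc $\im\tau>1$ around $c$, extended by $0$, and let $\rho_c$ be the uniform probability measure on its boundary. These discs are disjoint. For a probability measure $\rho$, the function $g_v(\rho,\cdot)$ attains its minimum $b$ at a point $y_0$ in the support of some $\nu_c$. On the disc around $c$,
\[ g_v(\rho,\cdot)=\mathcal G_c(\rho,\cdot)-\tfrac nV\mathcal G_c(\nu_c,\cdot)+H, \]
where $H\geq b$ is harmonic and $H(c)=g_v(\rho,\rho_c)$. Since $\mathcal G_c(\nu_c,\cdot)\leq2\pi/n$, we have $H(y_0)-b\leq2\pi/V$. Harnack's inequality gives $H(c)-b\ll n/V$. Hence
\[ g_v(\rho,\cdot)\geq\min_cg_v(\rho,\rho_c)-Cn^{-2}. \]
Using this for $\rho=\delta_x$ and then for $\rho=\rho_c$, we are reduced to bounding $g_v(\rho_c,\rho_{c'})$ from below. Now $g_v(\rho_c,\cdot)=g_v(c,\cdot)-\mathcal G_c(c,\cdot)+2\pi/V$, so $g_v(\rho_c,\rho_{c'})\geq g_v(c,\rho_{c'})$. By \eqref{eq:cusp}, the last term is $2\pi/n+O(n^{-2})$ if $c=c'$, and $O(n^{-2})$ otherwise.

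c) For finite $v$ this follows from \eqref{eq:finite}, since $\mathcal G_v(x,y)=-\log|t_c(x)-t_c(y)|_v$ on the disc around $c$. For archimedean $v$ it follows from b) if $\im\tau\leq n$. Otherwise $|t_c(y)|\leq|t_c(x)|\leq e^{-2\pi}$. By b) and the maximum principle, $g_v(x,y)+\epsilon_v$ is at least the Green function of the disc $\im\tau>2$, which is at least $-\log|t_c(x)|-C$.
\end{proof}

Now let $12\mid m\mid n$, and let $G\simeq\tg{m}{n}$ be the subgroup of $(\Z/n\Z)^2$ that defines the map $X(n)\to X_1(m,n)$. We call two points $x=(E,\iota)$ and $y=(E',\iota')$ of $X(n)$ \emph{linked} if there are isogenies $\phi:E\to E''$ and $\phi':E'\to E''$, of degrees $k$ and $l$, such that
\[ k+l\leq\sqrt N/10\qquad\text{and}\qquad\phi\iota=\phi'\iota'\text{ on }G. \]

\begin{lemma}\label{lem:upper}
Let $N$ be large, and let $x\neq y$ be linked. Then
\[ (x,y)\leq\frac1n\sum_{v:\ c_v(x)=c_v(y)}n_v\log^+|j(x)|_v+C\log n. \]
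\end{lemma}

\begin{proof}
We bound $g_v(x,y)$ at each place. Write $c=c_v(x)$ and $t=t_c$. At the finite places it suffices, by \eqref{eq:finite}, to bound $\mathcal G_v(x,y)$.

\emph{Finite $v$ with $|j(x)|_v>1$.} We may assume that $y$ lies in the disc around $c$, since otherwise $\mathcal G_v(x,y)=0$. The Tate parameters satisfy $q(y)^a=q(x)^b$ with $ab=kl$. So either $|t(y)|_v\neq|t(x)|_v$, or $t(y)/t(x)$ is a non-trivial root of unity of order dividing $nkl$. In both cases $\mathcal G_v(x,y)\leq\frac1n\log|j(x)|_v+\log|nkl|_v^{-1}$.

\emph{Finite $v$ with $|j(x)|_v\leq1$.} We claim that $\mathcal G_v(x,y)\leq\log|nkl|_v^{-1}$. Suppose not. Since $12\mid n$, Drinfeld level $n$ structures are represented by an affine scheme that is finite over $\Z[j]$ \cite{KatzMazur}. A function $f$ on this scheme is bounded by $1$ where $|j|_v\leq1$, so the maximum principle gives $\log|f(y)-f(x)|_v\leq-\mathcal G_v(x,y)$. Hence there is an isomorphism $\alpha:(E,\iota)\to(E',\iota')$ over $R:=\OO_v/nkl\,\mathfrak m_v$.

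By the theory of the formal group, reduction to $R$ is injective on $nkl$-torsion. The homomorphism $\phi-\phi'\alpha$ over $R$ has degree at most $2(k+l)<n$, and it kills a point of order $n$. Composing with its dual shows that the degree is $0$, so $\phi=\phi'\alpha$ over $R$. By injectivity, the duals of $\phi$ and $\phi'$ have the same kernel in characteristic $0$. So $\phi=\phi'\tilde\alpha$ for an isomorphism $\tilde\alpha:E\to E'$, which necessarily lifts $\alpha$. By injectivity again $\tilde\alpha\iota=\iota'$. This gives $x=y$, a contradiction.

\emph{Archimedean $v$.} Let $\tau$ be the coordinate of $x$, and let $\tau'$ be any lift of $y$ to the same upper half plane. We first show that $|\tau-\tau'|\gg1/N$. We may assume $|\tau-\tau'|<\frac1{10}$. In the bases $(\tau,1)$ and $(\tau',1)$, the two isogenies induce maps $A,A':\Z^2\to H_1(E'',\Z)$. They have determinants $k$ and $l$, and they are conformal for two comparable metrics, so $\det(A-A')\ll k+l$. They agree on $G$, so $N\mid\det(A-A')$. Hence $Aw_2=A'w_2$ for some oriented basis $(w_1,w_2)$ of $\Z^2$.

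The period ratios $\tau_1=Aw_1/Aw_2$ and $\tau_1'=A'w_1/Aw_2$ are the images of $\tau$ and $\tau'$ under one element of $\SL_2(\Z)$, and $\im\tau_1/\im\tau_1'=k/l$. If $k\neq l$, the hyperbolic distance between them is $\gg1/N$, as required. If $k=l$, then $\tau_1-\tau_1'$ is a non-zero element of $\frac1k\Z$. In this case the claim follows from
\[ \frac{|\tau-\tau'|^2}{\im\tau\im\tau'}=\frac{|\tau_1-\tau_1'|^2}{(\im\tau_1)^2}\geq\frac1{(k\im\tau)^2}. \]

The disc $\im\tau>\frac35$ around $c$ is embedded in $X(n)$, and it meets the support of $\mu_v$ only in that of $\nu_c$. Let $\mathcal G$ be its Green function. On this disc $g_v(x,\cdot)=\mathcal G(x,\cdot)+H+O(1/V)$, where $H\geq-\epsilon_v$ is harmonic. The function $g_v(\cdot,c)-\mathcal G(\cdot,c)$ is subharmonic on the disc. On the boundary $j$ is bounded and $\log|s_a|=O(\log n)$, so \eqref{eq:cusp} bounds this function by $Cn^{-1}\log n$. Therefore $H(c)\leq Cn^{-1}\log n$. Harnack's inequality now gives
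\[ g_v(x,y)\leq-\log|t(x)-t(y)|+C\log n \]
for $y$ in the disc $\im\tau\geq\frac7{10}$. By the maximum principle, $g_v(x,y)\leq C\log n$ outside this smaller disc. Inside it we have shown that $|t(x)-t(y)|\gg|t(x)|/(nN)$. If $c_v(y)\neq c$, then $|t(y)|\gg1$, so in fact $|t(x)-t(y)|\gg1/(nN)$. Summing over all places proves the lemma.
\end{proof}

\section{The height pairing on $X_1(m,n)$}\label{sec:pairing}

\begin{proposition}\label{prop:pairing}
Let $N=mn$ be large. Let $x\neq y$ be non-cuspidal points in $X_1(m,n)(\Qbar)$, and let $h\geq\max(h(x),h(y),n)$. Then
\begin{itemize}
\item[a)] $\ang{x,y}\leq Ch/(mn^2)$.
\end{itemize}
If $12\mid m$, then moreover
\begin{itemize}
\item[b)] $\ang{x,x}\geq h(x)/12-Cn$,
\item[c)] $\ang{x,y}\geq-C\bigl(\sigma_0(n)h/\sqrt N+(n/m)\log n\bigr)$.
\end{itemize}
\end{proposition}

For c) we need a zero estimate. Let $r$ be the largest even integer that is at most $\sqrt N/20$.

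\begin{lemma}\label{lem:zero}
Let $(E,\iota)$ and $(E',\iota')$ be points of $X(n)$ that are not linked. Then no non-zero section of $L:=\OO(r\cdot0)\boxtimes\OO(r\cdot0)$ on $E\times E'$ vanishes on $H:=\{(\iota a,\iota'a):a\in G\}$.
\end{lemma}

\begin{proof}
We have $L^2=2r^2$. If there were such a section, some irreducible component $B$ of its divisor would satisfy
\begin{equation}\label{eq:B}
\#(B\cap H)\geq N\,(L\cdot B)/(2r^2).
\end{equation}
Suppose $B^2>0$. The stabilizer of $B$ in $H$ has order at most $B^2$, because $B$ is a pullback from the quotient by this stabilizer. Hence, using the Hodge index theorem,
\[ \#(B\cap H)^2=\sum_{z\in H}\#\bigl(B\cap(B+z)\cap H\bigr)\leq2NB^2\leq N(L\cdot B)^2/r^2. \]
This contradicts \eqref{eq:B}, since $\sqrt N>2r$.

So $B$ is a translate of an elliptic curve $B_0$. Put $e:=[H:H\cap B_0]$. Then \eqref{eq:B} gives $e(L\cdot B_0)\leq2r^2$. In particular $e<N$, so $B_0$ is not one of the two factors. The maps from $E$ and $E'$ to $(E\times E')/(B_0+H)$ are then isogenies, and their degrees add up to $e(L\cdot B_0)/r\leq2r$. After changing the sign of one of them, they show that the points are linked.
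\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pairing}]
a) For $X(n)$ with $12\mid n$ this follows from \eqref{eq:FH} and Lemma \ref{lem:lower} b). The general case follows by pulling back to $X(12n)$.

From now on $12\mid m$. Then $X_1(m,n)=X(n)/U$, where $U$ is the group of matrices $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ with $b\in m\Z/n\Z$. Choose lifts $\tilde x$ and $\tilde y$, so that $\ang{x,y}=\sum_{\gamma\in U}\ang{\tilde x,\gamma\tilde y}$, and similarly for $\ang{x,x}$.

b) The group $\Gamma:=\Gamma(2)/\pm\Gamma(n)$ has order $V/6$, contains $U$, and acts freely away from the cusps. Since $X(2)$ has genus $0$, the class of $\sum_{\gamma\in\Gamma}\gamma\tilde x$ is zero. By \eqref{eq:FH},
\[ \ang{x,x}=-\sum_{\gamma\in\Gamma\setminus U}\ang{\tilde x,\gamma\tilde x}\geq\sum_{\gamma\in\Gamma\setminus U}(\tilde x,\gamma\tilde x)-\frac{h(x)}3-C. \]
Every cusp is fixed by at least $n/2-n/12$ elements of $\Gamma\setminus U$. By Lemma \ref{lem:lower} b) and c), the last sum is at least $\frac5{12}h(x)-Cn$.

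c) Suppose first that $\tilde x$ and $\tilde y$ are linked. Then so are $\tilde x$ and $\gamma\tilde y$ for all $\gamma\in U$. Let $U_c$ be the stabilizer of the cusp $c$ in $U$. Counting fixed points gives $\sum_c\#U_c\leq n\sum_b\gcd(b,n)\leq n^2\sigma_0(n)$. By Lemmas \ref{lem:upper} and \ref{lem:lower},
\begin{align*}
\sum_{\gamma\in U}(\tilde x,\gamma\tilde y)
&\leq\frac1n\sum_vn_v\,\#U_{c_v(\tilde x)}\log^+|j(x)|_v+C\frac nm\log n\\
&\leq\sum_c\#U_c\bigl((\tilde x,c)+Cn^{-2}\bigr)+C\frac nm\log n
\ll\frac{\sigma_0(n)h}{n}+\frac nm\log n.
\end{align*}
Together with \eqref{eq:FH} this proves c) in this case.

Suppose now that the points are not linked. Fix $\Qbar\subseteq\C$, and let $\tau_0$ and $\tau_1$ represent $\tilde x$ and $\tilde y$, with level structures $z_a(\tau)=(a_1\tau+a_2)/n$. The functions
\[ \theta_\nu(z,\tau):=\sum_{k\in\Z+\nu/r}e^{\pi irk^2\tau+2\pi irkz}\qquad(0\leq\nu<r) \]
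form a basis of the sections of $\OO(r\cdot0)$. Put
\[ F_\nu(a,\tau):=e^{\pi ira_1^2\tau/n^2}\,\theta_\nu(z_a(\tau),\tau)/\eta(r\tau). \]
By the Jacobi triple product, this is either $0$ or a root of unity times a Siegel function evaluated at $r\tau$. By Lemma \ref{lem:zero} there are $r^2$ elements $a\in G$ such that
\[ W(\tau):=\det\bigl(F_\nu(a,\tau_0)F_{\nu'}(a,\tau)\bigr)_{a,\,(\nu,\nu')} \]
does not vanish at $\tau_1$.

The function $W$ is a modular function over $\Qbar$ on some $X(n')$ with $n\mid n'$, and its poles are at the cusps. Its order of vanishing at a point does not depend on the basis of sections or on the trivializations. So its non-cuspidal zeros come from a $U$-invariant effective divisor $Z$ on $X(n)$, and $\tilde y\notin Z$. The norm of $W$ to $X(n)$ shows that the class of $Z$ is zero. Since $\eta(r\tau)^{r^2}W$ is a holomorphic modular form of weight $r^2/2$, we have $\deg Z\leq r^2V/24$.

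We next bound the heights of the points of $Z$. On the locus $|j|_v\leq1$ of $X(n')$ we have $\log^+|j(r\tau)|_v\leq Cre_v$. So by \eqref{eq:siegel}, on this locus
\[ \log|W|_v\leq r^2\bigl(\log^+|j(r\tau_0)|_v+Cre_v\bigr). \]
The norm of $W$ to the $j$-line is a polynomial. The sum of the heights of its roots is the weighted sum of its local logarithmic Mahler measures, and each Mahler measure is at most the supremum on $|j|_v\leq1$. Dividing by the degree of $X(n')\to X(n)$ and using \eqref{eq:isog}, we get $\sum_{z\in Z}h(z)\ll r^2Vh$.

Finally we bound the multiplicity $\mu$ of $\tilde x$ in $Z$. Let $T:=\lfloor r/8\rfloor$. The diagonal of $E\times E$ has trivial normal bundle, and $L$ has degree $2r$ on it. So the sections $\sum c_{\nu\nu'}\theta_\nu(z,\tau_0)\theta_{\nu'}(z',\tau_0)$ vanishing to order $2T$ along the diagonal form a subspace of codimension at most $4Tr\leq r^2/2$. By the heat equation, the $k$-th derivative of $\tau\mapsto\theta_{\nu'}(z_a(\tau),\tau)$ is given by a differential operator in $z'$ of order at most $2k$, which does not depend on $\nu'$. Hence each section in the subspace gives a combination of the columns that vanishes to order $T$ at $\tau_0$. It follows that $\mu\geq Tr^2/2\gg r^3$.

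Write $Z=\mu\sum_{\gamma\in U}\gamma\tilde x+Z'$ with $Z'$ effective. By a) for $X(n)$,
\[ -\mu\ang{x,y}=\ang{Z',\tilde y}\leq\frac CV\sum_{z\in Z'}(h(z)+h)\ll r^2h. \]
Thus $\ang{x,y}\geq-Ch/r$.
\end{proof}

\section{Hecke relations}\label{sec:relations}

A \emph{level} is a pair $\fl=(\Lambda\subseteq\Lambda')$ of $\Zh$-lattices in $\A_f^2$. Write $\Lambda'/\Lambda\simeq\tg{m}{n}$ and $N=mn$, and put
\[ \fM:=\{g\in M_2(\A_f):g\Lambda'\subseteq\Lambda\},\qquad\cK=\cK_\fl:=(1+\fM)\cap\GL(\Lambda). \]
Let $X_\fl/\Q$ be the modular curve of level $\cK$, and let $J$ be its Jacobian. It is $X_1(m,n)$ viewed over $\Q$, so it has $\varphi(m)$ geometric components. Its non-cuspidal points are the isogeny classes of pairs $(E,\eta\cK)$, where $\eta$ identifies $\A_f^2$ with the adelic Tate module of $E$.

A bi-$\cK$-invariant function $f$ on $\GL_2(\A_f)$ acts by $(E,\eta)\mapsto\sum_{u\cK}f(u)(E,\eta u)$. Its degree is $\deg f:=\sum_{u\cK}f(u)$. Translating $f$ by an element of $\Q^\times$ does not change its action. A double coset acts as a pullback followed by a pushforward, so
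\begin{equation}\label{eq:trivial}
|\ang{fD,D}|\leq\deg|f|\cdot|D|^2.
\end{equation}
We call $f$ a \emph{relation} if it is real, $\deg|f|<\infty$, and $f$ kills $J(\Q)\otimes\R$.

For $u\in\GL_2(\A_f)$ put $L_u:=\{\lambda\in\Lambda':(u-1)\lambda\in\Lambda\}$. The \emph{type} of $u$ is
\[ (k,l):=\bigl([\Lambda':uL_u],\,[\Lambda':L_u]\bigr). \]
It depends only on $\cK u\cK$, and $k=l\|u\|$. Let $C_{k,l}$ be the indicator function of the elements of type $(k,l)$. For $b\in\Z/n\Z$, let $F_{b,M}$ be the indicator function of $\{u\in b+\fM:\|u\|=M\}$. Put $T_M:=C_{M,1}=F_{1,M}$, so that $T_1$ is the identity. We have
\begin{equation}\label{eq:CF}
C_{k,l}(u)\leq F_{l,kl}(lu).
\end{equation}

In a suitable basis of $\Lambda$, the elements of $b+\fM$ are the matrices
\begin{equation}\label{eq:shape}
\begin{pmatrix}b+mx_1&nx_2\\mx_3&b+nx_4\end{pmatrix},\qquad x_i\in\Zh.
\end{equation}
Fix $x_1$ and $x_4$. The proportion of pairs $(x_2,x_3)$ for which $p^i$ divides the determinant is at most $(i+1)p^{-i}\gcd(p^i,N)$. The additive volume of $u\cK_p$ is $\|u\|_p^{-2}$ times that of $\cK_p$, where $\|u\|_p$ is the $p$-part of $\|u\|$, and the volume of $\cK_p$ is at least a third of that of $\fM_p$. Hence
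\begin{equation}\label{eq:deg}
\deg F_{b,M}\leq\sigma_0(MN)^3\,M\gcd(M,N).
\end{equation}

Define
\[ \Omega(z):=z\sum_{b\geq1}\frac{\sigma_1(b)}be^{-2\pi bz}=\sum_{a\geq1}\frac1{a^2}\cdot\frac{az}{e^{2\pi az}-1}\qquad(z>0). \]
The second formula shows that $\Omega$ is positive, decreasing, $O(e^{-z})$, and H\"older continuous with exponent $\frac12$. For $X,Y>0$ and an integer $t\geq1$ put
\[ R_{X,Y}:=\sum_{k,l}\frac{\Omega(k/X+l/Y)}{kl}\,C_{k,l},\qquad
L_{b,t,X}:=\sum_{t\mid M}\frac{e^{-M/X}}M\,F_{b,M}. \]

\begin{proposition}\label{prop:relations}
\begin{itemize}
\item[a)] If $X\geq t^2N$, then $L_{b,t,X}$ differs from a relation by a function $f$ with $\deg|f|\ll t^2N^3e^{-X/(t^2N)}$.
\item[b)] The function $R_{X,Y}+R_{N/Y,N/X}$ is a relation. In particular $R_{X,Y}$ is a relation if $XY=N$.
\end{itemize}
\end{proposition}

\begin{proof}
The Jacobian $J$ is isogenous to a product of powers of varieties $A_F$, and endomorphisms act faithfully on differentials. By Theorem \ref{thm:Kato}, a function is therefore a relation if it acts as zero on every $\pi$ with $L(F,1)=0$. This set of $\pi$ is stable under duals. Fix such a $\pi$ and put
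\[ \Theta^\pm(\Phi,z):=\int\Phi(g)e^{-2\pi z\|g\|}\|g\|^{-1}\pi(g^{\pm1})\,dg
=\frac1{2\pi i}\int_{(2)}\Gamma(s)(2\pi z)^{-s}Z^\pm(\Phi,1+s)\,ds. \]
Since $Z^+(\Phi,1)=0$, there is no pole at $s=0$. Moving the contour and using Theorem \ref{thm:GJ}, we get
\begin{equation}\label{eq:theta}
\Theta^+(\Phi,z)=\pm\Theta^-(\hat\Phi,1/z),
\end{equation}
with a sign independent of $\Phi$. Choose coordinates with $\Lambda'=\Zh^2$ and $\Lambda=A\Zh^2$, where $A=\mathrm{diag}(m,n)$. Then $\fM=AM_2(\Zh)$, and its dual lattice is $M_2(\Zh)A^{-1}$.

a) Let $\Phi$ be the indicator function of $\{g\in b+\fM:\det g\in t\Zh\}$, and let $z=1/(2\pi X)$. Then $\Phi$ is invariant under $t\fM$. So $\hat\Phi$ is bounded by $1$ and supported on $t^{-1}M_2(\Zh)A^{-1}$. This lattice contains at most $N^2\sigma_1(M)$ cosets of $\cK$ with $\|g\|=M/(t^2N)$, and a) follows from \eqref{eq:theta}.

b) Let $\Phi_\gamma$ run over the indicator functions of the $N^2$ cosets of $\fM$ in $M_2(\Zh)$, and put
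\[ \Psi(z_1,z_2):=\sum_\gamma\Theta^+(\Phi_\gamma,z_1)\Theta^-(\Phi_\gamma,z_2). \]
This is an integral of $\pi(u)$, where $u=g_1g_2^{-1}$, over the integral matrices $g_1\equiv g_2\pmod{\fM}$. For a given $u$, this condition says that the columns of $g_2$ lie in $L_u$. Since $L_u$ has $\sigma_1(b)$ sublattices of index $b$, we get, up to a constant factor,
\begin{equation}\label{eq:Psi}
\Psi(z_1,z_2)=\sum_{k,l}\sum_{b\geq1}\frac{\sigma_1(b)}{b^2kl}\,e^{-2\pi b(kz_1+lz_2)}\,\pi(C_{k,l}).
\end{equation}

On the other hand, \eqref{eq:theta} gives $\Psi(z_1,z_2)=\sum_\gamma\Theta^-(\hat\Phi_\gamma,1/z_1)\Theta^+(\check\Phi_\gamma,1/z_2)$. The sum $\sum_\gamma\hat\Phi_\gamma(g_1)\check\Phi_\gamma(g_2)$ equals $N^{-2}$ if $g_1A$, $g_2A$ and $g_1-g_2$ are integral, and is $0$ otherwise. Now put $u=g_1^{-1}g_2$. The condition says that the rows of $g_1$ lie in the dual of $\Lambda+(u-1)\Lambda'$, which has index $l$ in the dual of $\Lambda$. Thus $\|g_1\|=bl/N$ and $\|g_2\|=bk/N$, again with multiplicity $\sigma_1(b)$. We obtain
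\[ \Psi(z_1,z_2)=\Psi\Bigl(\frac1{Nz_2},\frac1{Nz_1}\Bigr). \]
Apply $z_1\partial_{z_1}+z_2\partial_{z_2}$ at $(1/X,1/Y)$ and use \eqref{eq:Psi}. This gives $\pi(R_{X,Y})=-\pi(R_{N/Y,N/X})$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Fix $0<\delta<1$. Suppose that $\tg{m_0}{n_0}\subseteq E(K)$ and
\[ [K:\Q]\leq(m_0\sqrt{N_0})^{1-\delta},\qquad N_0:=m_0n_0. \]
It suffices to reach a contradiction when $N_0$ is large in terms of $\delta$. Implied constants may now depend on $\delta$, and $a\lesssim b$ means $a\leq N_0^{o(1)}b$. By Theorem \ref{thm:HS}, $j(E)$ is not integral, and in particular $E$ does not have CM. We put
\[ \kappa:=\delta/8,\quad s:=\lceil100/\kappa^2\rceil,\quad Q:=N_0^{1/s},\quad
\theta_1:=\frac\kappa{20s^2},\quad\theta_2:=\frac{\kappa\theta_1}{100}. \]

\subsection{Choosing the level}

The sign condition of Proposition \ref{prop:pairing} a) fails when a Hecke translate of a point is one of its own conjugates. We choose a level at which this happens rarely.

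Identify the adelic Tate module of $E$ with $\A_f^2$. Let $\cU\subseteq\GL_2(\A_f)$ be the group of all maps $\phi\circ\sigma$, where $\sigma\in\Gal(\Qbar/\Q)$ and $\phi:E^\sigma\to E$ is a quasi-isogeny. It contains $\Q^\times$. Every level $\fl$ gives a point $x_\fl=(E,\mathrm{id})$ of $X_\fl$, and $(E,u)$ is a conjugate of $x_\fl$ exactly when $u\in\cU\cK_\fl$. Put
\[ U_\fl:=\cU\cap\cK_\fl,\qquad Z_\fl:=\Zh^\times\cap\cU\cK_\fl. \]
The degree of $x_\fl$ is $[\cU:\Q^\times U_\fl]$ times the number of isogeny classes of conjugates of $E$. We only use levels with $N\mid N_0$, so we may regard $Z_\fl$ as a subgroup of $(\Z/N_0\Z)^\times$.

The group $\cU$ has finite orbits on the tree of $\GL_2(\Q_p)$, so it preserves a vertex or an edge. Choose a lattice $\Lambda_p^0$ representing this vertex or an end of this edge, and equal to $\Z_p^2$ for almost all $p$. Every $u\in\cU$ with $\|u\|=1$ preserves $\Lambda_p^0$. Moreover, the two $p$-adic eigenvalues of any $u\in\cU$ have the same valuation.

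Call a divisor $r$ of $N$ \emph{admissible} if, for each $p$, the exponent $\ord_pr$ is even or equal to $\ord_pN$. For such an $r$ we define a level $\fl_r$ of index $N/r$, prime by prime. Let $e_1,e_2$ be the basis used in \eqref{eq:shape}, and let $a=\ord_pm$ and $c=\ord_pn$.
\begin{itemize}
\item If $\ord_pr=a+c$, take both lattices equal to $\Lambda_p^0$.
\item If $\ord_pr=2i<a+c$ and $i\leq a$, take $\Lambda_p\subseteq p^i\Lambda_p'$.
\item If $\ord_pr=2i<a+c$ and $i>a$, take $\ang{p^{i-a}e_1,e_2}\subseteq\ang{p^{i-a}e_1,p^{2i-a-c}e_2}$.
\end{itemize}
By \eqref{eq:shape} with $b=1$ and the choice of $\Lambda^0_p$, we have $U_\fl\subseteq U_{\fl_r}$ and $Z_\fl\subseteq Z_{\fl_r}$. The quantity $w(\fl):=m\sqrt N$ satisfies $w(\fl_r)\geq w(\fl)/r$.

\begin{lemma}\label{lem:descent}
Let $g,g'\in\cU$ and $z,z'\in\Zh^\times$, and suppose $F_{b,M}(zg)=F_{b,M}(z'g')=1$. Then $r=\gcd(M,N)$ is admissible, and $(zg)^{-1}z'g'\in\cK_{\fl_r}$.
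\end{lemma}

\begin{proof}
At the primes with $\ord_pM\geq a+c$ the claim follows from $\|g^{-1}g'\|=1$. Suppose $\ord_pM<a+c$. By \eqref{eq:shape}, the product of the diagonal entries of $zg$ has valuation $\ord_pM$. Their sum has valuation at least $\frac12\ord_pM$, because the eigenvalues have equal valuations. So both entries have valuation $i:=\frac12\ord_pM$, which is therefore an integer. Since $i<c$, a lift of $b$ to $\Z$ also has valuation $i$. It now follows from \eqref{eq:shape} that $b^{-1}zg$ lies in the $p$-component of $\cK_{\fl_r}$. The same holds for $b^{-1}z'g'$.
\end{proof}

Consider the pairs $(\fl,\cP)$, where $\fl$ is a level with $N\mid N_0$ and $\cP$ is a non-empty set of primes $q\nmid N_0$ in $(Q,2Q]$. Let $c(\fl,\cP)$ be the number of cosets of $Z_\fl$ that meet $\cP$. We fix a pair minimizing
\[ \Pi(\fl,\cP):=\deg(x_\fl)\,w(\fl)^{\kappa-1}\,c(\fl,\cP)^{2/\kappa}\,(Q/\#\cP)^{1/\theta_2}. \]
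The original level, with all the available primes, has $\Pi\lesssim N_0^{-7\kappa/2}Q^{2/\kappa}$. So the minimum is at most $N_0^{-\kappa}$.

From now on $m$, $n$ and $N$ refer to this $\fl$. Let $d:=\deg x_\fl$ and $h:=h(x_\fl)$, and let $D$ be the sum of the conjugates of $x_\fl$. Then
\begin{equation}\label{eq:min}
d\leq(m\sqrt N)^{1-\kappa}N_0^{-\kappa},\qquad N\geq N_0^\kappa,\qquad\#\cP\geq QN_0^{-\theta_2}.
\end{equation}
Since $X_\fl$ is a fine moduli space, Lemma \ref{lem:height} gives
\begin{equation}\label{eq:h}
Nn/d\lesssim h.
\end{equation}
Comparing $(\fl,\cP)$ with $(\fl_r,\cP)$ gives $\deg x_\fl\leq r^{1-\kappa}\deg x_{\fl_r}$, and hence $[U_{\fl_r}:U_\fl]\leq2r^{1-\kappa}$.

For $z\in\Zh^\times$ put $(\ang zf)(u):=f(z^{-1}u)$. The divisor $(\ang zf)D$ depends only on the coset $zZ_\fl$. The multiplicity of $D$ in $fD$ is
\[ \omega(f):=\sum_{u\in\cU/U_\fl}f(u). \]
Let $\cN\subseteq\Q_{>0}$ be generated by the numbers $\|u\|$ for $u\in\cU$ and by the primes dividing $N_0$. Let $r=\gcd(M,N)$. Lemma \ref{lem:descent} gives the following two facts.
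\begin{itemize}
\item[(M1)] We have $\omega(\ang zF_{b,M})\leq2r^{1-\kappa}$, and $\omega(\ang zF_{b,M})=0$ unless $M\in\cN$.
\item[(M2)] The $z$ with $\omega(\ang zF_{b,M})\neq0$ lie in a single coset of $Z_{\fl_r}$.
\end{itemize}
By \eqref{eq:CF}, both facts also hold for $C_{k,l}$, with $M=kl$. We will use them together with the bound
\begin{equation}\label{eq:moment}
\sum_{M\in\cN\cap\Z}\sigma_0(M)\gcd(M,N)^{1-\kappa/2}M^{\kappa/4-1}\lesssim1.
\end{equation}
To prove it, write $M=rM'$ with $r=\gcd(M,N)$. This reduces it to $\sum_{M'\in\cN\cap\Z}M'^{-2/3}\lesssim1$. Modulo squares, $\cN$ is an $\F_2$-vector space of dimension $e=O(\log N_0)$. Choose primes $p_1,\dots,p_e$ whose exponents are coordinates on this space. Then the last sum is at most $\zeta(4/3)\prod_i(1+p_i^{-2/3})\leq\exp(O(e^{1/3}+1))$, as required.

\subsection{The sign condition}

We use the functions $R_{X,Y}$ and $L_{b,t,X}$ only with $X,Y\leq N_0^{5/4}$. We tacitly drop their terms with $kl>N_0^3$ or $M>N_0^3$. By \eqref{eq:deg} these terms have total degree $O(N_0^{-100})$, so by \eqref{eq:trivial} dropping them affects none of the estimates below. For the same reason we may treat $L_{b,t,X}$ as a relation when $X\geq t^2NQ/4$. From \eqref{eq:CF} and \eqref{eq:deg} we get
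\[ \deg R_{X,Y}\lesssim XY,\qquad\deg L_{b,t,X}\lesssim X. \]

By \eqref{eq:isog} and \eqref{eq:h}, all the points that occur have height $O(h)$, and $h\geq n$. Put $\fe:=C_1d^2h/(\varphi(m)mn^2)$ for a large constant $C_1$, and define the linear functional
\[ \nu(f):=\omega(f)|D|^2+\fe\deg f-\ang{fD,D}. \]
Suppose $f\geq0$. Then $fD-\omega(f)D$ is effective and disjoint from $D$. Since $D$ has $d/\varphi(m)$ points on each geometric component, Proposition \ref{prop:pairing} a) and \eqref{eq:trivial} give
\begin{equation}\label{eq:sign}
0\leq\nu(f)\leq(2|D|^2+\fe)\deg f\qquad(f\geq0).
\end{equation}
So $\nu$ is monotone. If $f$ is a relation, then $\nu(f)=\omega(f)|D|^2+\fe\deg f$.

\begin{proposition}\label{prop:strip}
For $Q^2\leq X\leq N/Q^2$ we have
\[ \sum_{X/2<M\leq X}\frac{\nu(T_M)}M\lesssim\Delta:=N_0^{-\theta_2}|D|^2+NQ^5\fe. \]
\end{proposition}

\begin{proof}
Let $Y:=N/X$ and $f:=R_{X,Y}$, and write $\psi(k,l):=\Omega(k/X+l/Y)/(kl)$. Let $q\nmid N_0$ be a prime in $(Q,2Q]$, to be chosen later. Let $\varpi$ be the idele that is $q$ at $q$ and $1$ elsewhere. Translation by $\varpi$, that is $g\mapsto g(\,\cdot\,\varpi)$, has the same effect on the action of a function $g$ as $\ang z$ with $z=q/\varpi$. Since $z\equiv q\pmod{N_0}$, we denote it by $\ang q$.

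Let $\gamma$ run over the $q+1$ cosets in $\cK\,\mathrm{diag}(\varpi,1)\,\cK$, and put
\begin{equation}\label{eq:fq}
f_q(u):=\bigl(1+\tfrac1q\bigr)\bigl(f(u)+f(u\varpi)\bigr)-\sum_\gamma f(u\gamma).
\end{equation}
This is the product of $f$ with a Hecke operator, so it is a relation, and $\deg|f_q|\lesssim NQ$. Put
\[ S(k,l):=\psi(k,l)-q\psi(qk,l)\geq0,\qquad S'(k,l):=\psi(k,l)-q\psi(k,ql)\geq0. \]
Let $u$ have type $(k,l)$, and let $q^\alpha,q^\beta$ with $\alpha\geq\beta$ be its elementary divisors at $q$. The positive exponents contribute to $k$ and the negative ones to $l$. Of the elements $u\gamma$, there are $q$ with exponents $\{\alpha+1,\beta\}$ and one with exponents $\{\alpha,\beta+1\}$. Therefore
\[ f_q(u)=\begin{cases}
(1+\frac1q)\bigl(S(k,l)+\psi(q^2k,l)\bigr)&\text{if }\beta\geq0,\\[2pt]
(1+\frac1q)\bigl(\psi(k,l)+S'(k,l/q^2)\bigr)&\text{if }\alpha<0,\\[2pt]
S(k,l)+\frac1q\psi(k,l)+(1+\frac1q)\psi(qk,l/q)-\psi(k,l/q)&\text{if }\alpha\geq0>\beta.
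\end{cases} \]
Only the very last term is negative. Let $B_q(u):=\psi(k,l/q)$ in the third case, and $B_q(u):=0$ otherwise. Then $f_q+B_q\geq\sum_{k,l}S(k,l)C_{k,l}$, and $S(M,1)\gg1/M$ for $X/2<M\leq X$. So it suffices to bound $\nu(f_q)$ and $\nu(B_q)$ from above.

By H\"older continuity and the inequalities $X,Y\geq Q^2$, both $S(k,l)$ and $S'(k,l)$ are $O(Q^{-\kappa/4}(kl)^{\kappa/4-1})$. The other positive terms satisfy the same bound, because $q\mid l$ in the second and third cases. In the second case $(k,l/q^2)$ is the type of $u\varpi$. So (M1) and \eqref{eq:moment} give $\omega(f_q)\lesssim Q^{-\kappa/4}$, and hence $\nu(f_q)\lesssim\Delta$ for every $q$.

It remains to find a $q$ with $\nu(B_q)\lesssim\Delta$. We call a coset of $Z_\fl$ a \emph{class}, and distinguish two cases.

\smallskip
\emph{Case 1: $c(\fl,\cP)\leq N_0^{\theta_1}$.} By \eqref{eq:min}, some class contains at least $QN_0^{-2\theta_1}$ primes of $\cP$. The products of $s$ of them give $\gg N_0^{1-2s\theta_1}$ integers in a single class, and these integers are at most $2^sN_0$. So $Z_\fl$ has index $\ll N_0^{2s\theta_1}=Q^{\kappa/10}$ in $(\Z/N_0\Z)^\times$. It follows that $Z_\fl$ has $\lesssim Q^{\kappa/10}$ orbits on $\Z/n\Z$. Let $b$ run over representatives of these orbits, and note that $\nu(F_{b,M})$ depends only on the orbit of $b$.

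The function $B_q$ is supported on the types with $q\mid l$, where it is $\ll qe^{-k/X-l/(qY)}/(kl)$. By \eqref{eq:sign}, the terms with $kl>NQ^2$ are negligible. By \eqref{eq:CF}, the other terms contribute
\[ \lesssim q\sum_b\nu(L_{b,q,NQ^3})\lesssim Q^{\kappa/10}\Bigl(q\sum_{M\in\cN,\ q\mid M}\frac{\gcd(M,N)^{1-\kappa}}M\,|D|^2+NQ^4\fe\Bigr). \]
Here we used that $L_{b,q,NQ^3}$ is a relation, together with (M1). Summing the inner sum over all primes $q\nmid N_0$ in $(Q,2Q]$ gives $\lesssim Q^{-\kappa/4}$, by \eqref{eq:moment}. So for one of these primes the inner sum is $\lesssim Q^{-1-\kappa/4}$, and then $\nu(B_q)\lesssim\Delta$.

\smallskip
\emph{Case 2: $c(\fl,\cP)>N_0^{\theta_1}$.} Let $r$ be admissible, and suppose that $\cP'\subseteq\cP$ satisfies $c(\fl_r,\cP')\leq c(\fl,\cP)r^{-\kappa/2}N_0^{-\theta_2}$. Comparing $\Pi(\fl_r,\cP')$ with $\Pi(\fl,\cP)$ gives
\begin{equation}\label{eq:few}
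\#\cP'\leq N_0^{-2\theta_2^2/\kappa}\,\#\cP.
\end{equation}
We discard some of the classes meeting $\cP$, in two steps. First, for each admissible $r$, we discard the classes in those cosets of $Z_{\fl_r}$ that contain more than $r^{\kappa/2}N_0^{\theta_2}$ classes meeting $\cP$. By (M2), for each $(k,l)$ there are now at most $\gcd(kl,N)^{\kappa/2}N_0^{\theta_2}$ remaining classes $z$ with $\omega(\ang zC_{k,l})\neq0$. Second, we discard the remaining classes for which this happens with some $kl\leq N_0^{\theta_1/5}$. There are at most $N_0^{3\theta_1/5+\theta_2}$ of these. Inequality \eqref{eq:few} applies to each discarded set of primes, with $r=1$ in the second step. So at least half of $\cP$ remains.

Put $\omega_z:=\sum_{k,l}\omega(\ang zC_{k,l})/(kl)$. By (M1) and \eqref{eq:moment}, the sum of $\omega_z$ over the remaining classes is $\lesssim N_0^{\theta_2-\kappa\theta_1/20}=N_0^{-4\theta_2}$. By \eqref{eq:min}, there is then a class $z$ whose set of primes $\cP_z\subseteq\cP$ satisfies
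\[ Q\omega_z\lesssim N_0^{-3\theta_2}\,\#\cP_z. \]
If $B_q(u)\neq0$, then $u\varpi$ has type $(k',l')=(qk,l/q)$, and
\[ B_q(u)=\frac{q\,\Omega\bigl(k'/(qX)+l'/Y\bigr)}{k'l'}\leq2Q\,R_{2QX,Y}(u\varpi). \]
Here $q\mid k'$, and each $k'$ that occurs has $O(1)$ prime factors larger than $Q$. The operators $\ang q$ for $q\in\cP_z$ all act on $D$ in the same way. Hence
\[ \sum_{q\in\cP_z}\nu(B_q)\ll Q\,\nu\bigl(\ang z(R_{2QX,Y}+R_{X,Y/(2Q)})\bigr)\lesssim Q\omega_z|D|^2+NQ^2\fe, \]
by Proposition \ref{prop:relations} b). So $\nu(B_q)\lesssim\Delta$ for some $q\in\cP_z$.
\end{proof}

\subsection{The contradiction}

We first treat the $M$ above the range of Proposition \ref{prop:strip}. Let $X=NQ^6$. The relation $L_{1,1,2X}-L_{1,1,X}$ is a combination of the $T_M$ with non-negative coefficients. These are $O(1/\max(M,X))$, and they are $\gg1/X$ for $M\leq X$. By (M1) and \eqref{eq:moment}, the value of $\omega$ on this relation is $\lesssim N^{-\kappa/4}\leq Q^{-25}$. Hence
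\[ \sum_{N/Q^2<M\leq NQ^6}\frac{\nu(T_M)}M\lesssim Q^8\bigl(Q^{-25}|D|^2+NQ^6\fe\bigr). \]
By definition $|\ang{T_MD,D}|\leq\omega(T_M)|D|^2+\fe\deg T_M+\nu(T_M)$. Combining the last estimate with Proposition \ref{prop:strip}, \eqref{eq:deg} and \eqref{eq:moment}, we get
\begin{equation}\label{eq:total}
\sum_{Q^2<M\leq NQ^6}\frac{|\ang{T_MD,D}|}M\lesssim N_0^{-\theta_2}|D|^2+NQ^{14}\fe.
\end{equation}

Now consider the relation $\sum_{t\leq Q^2}\mu(t)L_{1,t,NQ^5}$. The coefficient of $T_1$ in it is $1-o(1)$. The coefficient of $T_M$ vanishes for $1<M\leq Q^2$, and is always at most $\sigma_0(M)e^{-M/(NQ^5)}/M$ in absolute value. The terms with $M>NQ^6$ are negligible. So $|D|^2$ is $\lesssim$ the left side of \eqref{eq:total}. Absorbing the term $N_0^{-\theta_2}|D|^2$, we get
\begin{equation}\label{eq:small}
|D|^2\lesssim NQ^{14}\fe\lesssim Q^{14}\,\frac dN\,dh\leq N_0^{-\kappa/2}dh.
\end{equation}

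On the other hand, pull $D$ back to the level $(\mathrm{lcm}(m,12),\mathrm{lcm}(n,12))$. This cover has bounded degree, and it is unramified over $D$ because $E$ does not have CM. So the pullback is reduced, and it has $O(d/\varphi(m))$ points on each geometric component. By Proposition \ref{prop:pairing} b) and c),
\[ |D|^2\geq d\left(\frac h{12}-Cn-\frac{Cd}{\varphi(m)}\Bigl(\frac{\sigma_0(n)h}{\sqrt N}+\frac nm\log n\Bigr)\right). \]
By \eqref{eq:h}, the three error terms in the bracket are respectively
\[ \lesssim\frac dN\,h,\qquad\lesssim\frac d{m\sqrt N}\,h,\qquad\lesssim\frac{d^2}{m^2N}\,h. \]
All three are $o(h)$ by \eqref{eq:min}. So $|D|^2\geq dh/13$, which contradicts \eqref{eq:small}. This proves Theorem \ref{thm:main}.\qed

\begin{remark}\label{rem:end}
The factor $\sqrt{n/m}$ is lost in the last step. The bound \eqref{eq:small} is useful as soon as $d\leq N^{1-\eps}$. Proposition \ref{prop:pairing} c), however, allows only about $\sqrt N$ conjugates on each geometric component, while the expected bound would require about $n$. We do not know how to close this gap.
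\end{remark}

\end{document}
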